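\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The Marchenko--Pastur lower edge\\ in the Kadison--Singer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marcus, Spielman and Srivastava proved that independent random vectors whose
covariances sum to the identity and have traces at most $\eps$ admit an outcome
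with upper frame bound $(1+\sqrt\eps)^2$. We prove a lower counterpart in the
whole range $0<\eps<1$: if the covariances have norm at most $\alpha$, some
outcome has lower frame bound $(1-\sqrt\eps)^2-16\sqrt\alpha$, whatever the
dimension. The main term is optimal, and a loss depending on $\alpha$ is
unavoidable. For commuting covariances we reduce the loss to $\alpha$, which is
the optimal order. As applications, we find the asymptotically optimal constant
for splitting a Parseval frame into frames, up to the critical number of parts,
and we obtain stratified discretizations of $L_2$-norms with arbitrarily small
oversampling.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many selection problems in frame theory, experimental design and sampling ask
for one vector from each of several given sets, such that the chosen vectors
form a good frame. A fractional solution to such a problem is a family of
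independent random vectors $v_1,\dots,v_n\in\C^d$ with finite supports. We write
$A_i=\E\,v_iv_i^*$ for their covariances and assume that
\begin{equation}\label{eq:iso}
\sum_{i=1}^n A_i=I
\qquad\text{and}\qquad
\Tr(A_i)\le\eps\quad\text{for all } i.
\end{equation}
By an \emph{outcome} we mean a value that $(v_1,\dots,v_n)$ takes with positive
probability. The solution of the Kadison--Singer problem by Marcus, Spielman and
Srivastava (MSS) rests on the following bound.

\begin{prop}[\cite{MSS2}, Theorem 1.4]\label{prop:MSS}
If \eqref{eq:iso} holds, then some outcome satisfies
\[
\lambda_{\max}\Big(\sum_{i=1}^n v_iv_i^*\Big)\le(1+\sqrt\eps)^2 .
\]
\end{prop}

The right hand side is the upper edge of the Marchenko--Pastur law with
parameter $\eps$. For stable reconstruction, it is the smallest eigenvalue that
matters. Here the lower edge of the same law is known to be attainable when all
covariances are equal, in which case one can take $\eps=d/n$.

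\begin{prop}[\cite{LWZ}, Section 3.1]\label{prop:iid}
If $n\ge d$ and the $v_i$ are identically distributed with covariance $I/n$,
then some outcome satisfies
\[
\lambda_{\min}\Big(\sum_{i=1}^n v_iv_i^*\Big)\ge\Big(1-\sqrt{\frac{d-1}{n}}\Big)^2 .
\]
\end{prop}

Estimates of this form go back to the lower barrier of Batson, Spielman and
Srivastava~\cite{BSS}. It is natural to ask when $(1-\sqrt\eps)^2$ can be
attained for vectors with different distributions. This is the rounding problem
for the smallest eigenvalue under partition constraints, see~\cite{BLS}.
Two-sided results such as \cite{BCMS,KLS,MSS2} give lower bounds for special
distributions, but they have the form $1-O(\sqrt\eps)$ and are void as $\eps$
approaches the critical value $1$. Chen and Liu~\cite{CL} treat non-identical
distributions in the opposite regime, with fewer vectors than dimensions.

It turns out that the answer depends on a second parameter. In addition
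to~\eqref{eq:iso}, we assume
\begin{equation}\label{eq:norm}
\|A_i\|\le\alpha\quad\text{for all } i,
\end{equation}
where $\|\cdot\|$ is the operator norm. Our main result says that the
Marchenko--Pastur edge is attained up to an error which depends on $\alpha$
alone.

\begin{theorem}\label{thm:main}
Let $0<\eps<1$ and $\alpha>0$. If \eqref{eq:iso} and \eqref{eq:norm} hold, then
some outcome satisfies
\[
\lambda_{\min}\Big(\sum_{i=1}^n v_iv_i^*\Big)\ge(1-\sqrt\eps)^2-16\sqrt\alpha .
\]
The same lower bound holds for all roots of the mixed characteristic polynomial
$\E\det\big(xI-\sum_i v_iv_i^*\big)$.
\end{theorem}

For commuting covariances, a different argument gives a smaller error.

\begin{theorem}\label{thm:commuting}
If, in addition, the matrices $A_i$ commute, then Theorem~\ref{thm:main} holds
with the bound $(1-\sqrt\eps)^2-\alpha$.
\end{theorem}

The next result limits possible improvements of both theorems.

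\begin{prop}\label{prop:sharp}
Let $0<\eps<1$, $\eta>0$ and $\alpha=\eps/k$ with $k\in\N$. There are independent
finitely supported random vectors with diagonal covariances that satisfy
\eqref{eq:iso} and \eqref{eq:norm}, and for which every outcome has
\[
\lambda_{\min}\Big(\sum_{i=1}^n v_iv_i^*\Big)
\le\big(\sqrt{1-\alpha}-\sqrt\eps\big)_+^2+\eta .
\]
\end{prop}

Hence the best dimension-free bound under \eqref{eq:iso} and \eqref{eq:norm}
converges to $(1-\sqrt\eps)^2$ as $\alpha\to0$, for every $0<\eps<1$. Moreover,
since
\[
\big(\sqrt{1-\alpha}-\sqrt\eps\big)^2=(1-\sqrt\eps)^2-(1-\sqrt\eps)\,\alpha+O(\alpha^2),
\]
the error in Theorem~\ref{thm:commuting} has the right order for each fixed
$\eps$.

\begin{remark}
Condition \eqref{eq:norm} does not require the vectors to be short, since
$\Tr(A_i)$ may be close to $1$. It only says that no single covariance carries
more than a fraction $\alpha$ of any direction. For Gaussian vectors, the same
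parameter measures the distance to the free model in the work of Bandeira,
Boedihardjo and van Handel~\cite{BBvH}. Their estimates hold with high
probability and contain logarithms of the dimension. Theorem~\ref{thm:main}
concerns one outcome, but allows arbitrary distributions and has no such
factors.
\end{remark}

\begin{remark}
We do not determine the exact dependence on $\alpha$. In particular, we do not
know whether $\sqrt\alpha$ can be replaced by $\alpha$ for non-commuting
covariances. We also do not claim that one outcome satisfies both
Proposition~\ref{prop:MSS} and Theorem~\ref{thm:main}, or that it can be found in
polynomial time.
\end{remark}

The proofs use the multivariate barrier method of~\cite{MSS2}. In that method,
one carries an upper bound on a logarithmic derivative through an induction. Our
new ingredient is to carry a \emph{lower} bound on the same quantity along with
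it, at a second base point. Each of the two bounds is needed to propagate the
other.

We begin with the applications: Section~\ref{sec:frames} deals with partitions
of frames and graphs, and Section~\ref{sec:sampling} with stratified sampling.
Theorems~\ref{thm:main} and~\ref{thm:commuting} are proved in
Section~\ref{sec:proof}, and the examples showing optimality are constructed in
Section~\ref{sec:examples}.

\section{Partitions into frames}
\label{sec:frames}

A finite or countable family $(u_i)$ in a Hilbert space $H$ is a \emph{Parseval
frame} if $\sum_i|\langle f,u_i\rangle|^2=\|f\|^2$ for all $f\in H$. If
$\|u_i\|^2\le\delta$, then a finite Parseval frame can be split into $r$ parts
with upper frame bound $(1+\sqrt{r\delta})^2/r$, see
\cite[Corollary~1.5]{MSS2}. If all parts are to be frames, one cannot in general
go beyond $r=1/\delta$, since a Parseval frame of $\C^d$ with
$\|u_i\|^2=\delta$ has only $d/\delta$ elements. Theorem~\ref{thm:main} gives
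lower frame bounds for almost all $r$ below this threshold.

\begin{coro}\label{cor:frames}
Let $(u_i)$ be a Parseval frame of $H$ with $\|u_i\|^2\le\delta$, and let
$r\in\N$ with $r\delta<1$. Then there is a partition $S_1,\dots,S_r$ of the index
set such that, for all $j$ and all $f\in H$,
\[
\sum_{i\in S_j}|\langle f,u_i\rangle|^2
\ge\frac{(1-\sqrt{r\delta})^2-16\sqrt\delta}{r}\,\|f\|^2 .
\]
\end{coro}

\begin{proof}
First let the frame be finite. As in \cite{MSS2}, put
$v_i=\sqrt r\,e_{j(i)}\otimes u_i\in\C^r\otimes H$, where the $j(i)$ are
independent and uniform in $\{1,\dots,r\}$. The covariances
$A_i=I_r\otimes u_iu_i^*$ satisfy \eqref{eq:iso} and \eqref{eq:norm} with
$\eps=r\delta$ and $\alpha=\delta$. The matrix $\sum_iv_iv_i^*$ is block diagonal
with blocks $r\sum_{j(i)=j}u_iu_i^*$, so Theorem~\ref{thm:main} gives the claim.

For an infinite frame, take finite-dimensional spaces
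$E_1\subset E_2\subset\dots$ with dense union. The projections of the $u_i$ onto
$E_k$ form a Parseval frame of $E_k$. Choose a tail of this frame whose frame
operator $T$ has norm at most $\min(\delta,1/k)$, and replace it by finitely
many orthogonal vectors with frame operator $T$. Apply the finite case, discard
the added vectors, and distribute the tail arbitrarily. The resulting partition
satisfies the claim on $E_k$ up to an error $\|f\|^2/k$. As maps to
$\{1,\dots,r\}$, these partitions have a pointwise convergent subsequence. By
dominated convergence, the limit satisfies the claim on every $E_k$, and hence
on $H$.
\end{proof}

The constant is asymptotically optimal, as we show in
Section~\ref{sec:examples}.

\begin{prop}\label{prop:frames-sharp}
For any $r$ and $\delta$ with $r\delta<1$, the constant in
Corollary~\ref{cor:frames} cannot be replaced by a number larger than
\[
\frac1r\cdot\frac{(1-\sqrt{r\delta})^2}{(1-\sqrt\delta)^2}.
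\]
\end{prop}

Thus the best constant equals $\frac1r\big((1-\sqrt{r\delta})^2+O(\sqrt\delta)\big)$
as $\delta\to0$, uniformly in $1\le r<1/\delta$.

\begin{example}[Graph decompositions]
Let $G$ be a connected graph with Laplacian $L$ in which every edge has
effective resistance at most $\delta$. The vectors $L^{-1/2}(e_x-e_y)$, for the
edges $xy$, form a Parseval frame of the range of $L$, and their squared norms
are the effective resistances. So for $r<1/\delta$, the edges can be split into
$r$ subgraphs whose Laplacians satisfy
\[
L_j\succcurlyeq\frac{(1-\sqrt{r\delta})^2-16\sqrt\delta}{r}\,L .
\]
\end{example}

\begin{example}[Signings of bipartite graphs]
Consider a finite bipartite graph whose left degrees are at least $a$ and whose
right degrees are at most $b<a$. Give independent random signs to the entries
of its biadjacency matrix, with rows indexed by the left vertices, and divide
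each row by the square root of its degree. The columns have diagonal covariances
satisfying \eqref{eq:iso} and \eqref{eq:norm} with $\eps=b/a$ and $\alpha=1/a$.
By Theorem~\ref{thm:commuting}, some signed biadjacency matrix $B$ satisfies
\[
\lambda_{\min}(BB^\top)\ge\big(\sqrt a-\sqrt b\big)^2-1 .
\]
\end{example}

\section{Stratified sampling}
\label{sec:sampling}

Let $(D,\mu)$ be a probability space and let $V\subset L_2(D,\mu)$ be an
$m$-dimensional space of pointwise defined functions. For every $n>m$, there are
points with
\begin{equation}\label{eq:unstratified}
\frac1n\sum_{i=1}^n|f(x_i)|^2\ge\Big(1-\sqrt{\frac mn}\Big)^2\|f\|_2^2
\qquad\text{for all } f\in V,
\end{equation}
see \cite[Section~2]{CDKU}. This says nothing about where the points lie.
Theorem~\ref{thm:main} allows us to prescribe how many of them fall into each
part of a partition, at almost no cost.

Let $a=(a_1,\dots,a_m)^\top$ be an orthonormal basis of $V$, and let
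$D_1,\dots,D_s$ be a partition of $D$ into sets of positive measure. The
\emph{local dimensions}
\[
m_j:=\int_{D_j}|a(x)|^2\,d\mu(x)
\]
do not depend on the basis and sum to $m$.

\begin{coro}\label{cor:strata}
Let $0<\eps<1$ and $n_0\in\N$, and let $n_j\ge\max(m_j/\eps,\,n_0)$ be integers.
Then there are points $x_{j,1},\dots,x_{j,n_j}\in D_j$, not necessarily distinct,
such that for all $f\in V$,
\[
\sum_{j=1}^s\frac{\mu(D_j)}{n_j}\sum_{i=1}^{n_j}|f(x_{j,i})|^2
\ge\Big((1-\sqrt\eps)^2-\frac{16}{\sqrt{n_0}}\Big)\|f\|_2^2 .
\]
\end{coro}

\begin{proof}
The matrices $G_j=\int_{D_j}aa^*\,d\mu$ sum to $I$ and have trace $m_j$. In
finite dimension, the mean of an integrable random element lies in the convex
hull of its range. So there is a finitely supported probability measure on $D_j$
under which $a(x)a(x)^*$ has mean $G_j/\mu(D_j)$. Draw the $x_{j,i}$
independently from these measures and put
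$v_{j,i}=\sqrt{\mu(D_j)/n_j}\;a(x_{j,i})$. The covariances $G_j/n_j$ sum to $I$,
and they have trace at most $\eps$ and norm at most $1/n_0$. It remains to apply
Theorem~\ref{thm:main}.
\end{proof}

If all local dimensions are large, the choice $n_j=\lceil m_j/\eps\rceil$ gives
asymptotically the constant of~\eqref{eq:unstratified}, for any oversampling
factor $1/\eps>1$. The loss depends neither on $m$ nor on the number of strata.
For finite $D$, this is a rounding theorem for E-optimal design with repetitions
and a separate budget for each group of experiments; the case of one budget is
treated in~\cite{LWZ}.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:commuting}}
\label{sec:proof}

\subsection{Recap on stable polynomials}

Let $\HH_d$ be the real space of Hermitian $d\times d$ matrices. For a real
polynomial $P$ on $\HH_d$, we write $\partial_AP(M)=\frac{d}{ds}P(M+sA)|_{s=0}$.
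Where $P(M)\ne0$, we define the \emph{potential}
\[
\Phi^P_B(M):=\frac{\partial_BP(M)}{P(M)},\qquad B\succcurlyeq0 .
\]
For $P=\det$, this is $\Tr(BM^{-1})$. Let $\mathcal S$ be the class of all $P$
such that, for any $M\in\HH_d$ and $B_1,\dots,B_k\succcurlyeq0$, the polynomial
$P(M+\sum_jz_jB_j)$ either vanishes identically or has no zero with all
$\operatorname{Im}z_j>0$. We use the following known facts.

\begin{enumerate}[(i)]
\item\label{f:closed}
The determinant belongs to $\mathcal S$, see \cite[Proposition~2.4]{BB}. If
$P\in\mathcal S$, $A\succcurlyeq0$ and $\beta\in\R$, then
$(\beta+\partial_A)P\in\mathcal S$. This follows from the Lieb--Sokal lemma and
the closure of stability under real specialization, see~\cite{Wagner}.

\item\label{f:interlace}
Put $P_0=\det$ and $P_j=(1+\partial_{A_j})P_{j-1}$. Then
\[
\E\det\Big(xI-\sum_{i=1}^nv_iv_i^*\Big)=(-1)^dP_n(-xI).
\]
This polynomial is real-rooted, and for some outcome,
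$\lambda_{\min}(\sum_iv_iv_i^*)$ is at least its smallest root. See
\cite[Section~4]{MSS2} and \cite[Theorem~2.7]{MSS3}.

\item\label{f:pick}
If $P\in\mathcal S$, $P(M)\ne0$ and $A,B\succcurlyeq0$, there are nonzero real
numbers $r_k$, which we call the \emph{root distances} of $P$ at $M$ in the
direction $A$, such that
\begin{equation}\label{eq:product}
P(M+sA)=P(M)\prod_k\Big(1+\frac s{r_k}\Big),
\qquad
\Phi^P_A(M+sA)=\sum_k\frac1{s+r_k}.
\end{equation}
Moreover, there are $c\in\R$ and $c',w_k\ge0$ with
\begin{equation}\label{eq:pick}
\Phi^P_B(M+sA)=c-c's+\sum_k\frac{w_k}{s+r_k}.
\end{equation}
\end{enumerate}

For completeness, we recall the argument for \eqref{f:pick}, which is the one in
Tao's exposition~\cite{Tao}. The polynomial $P(M+sA)$ is real and has no zeros in
the upper half-plane, which gives \eqref{eq:product}. For $\operatorname{Im}s>0$,
the zeros $y_j$ of $y\mapsto P(M+sA+yB)$ are nonzero and lie in the closed lower
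half-plane. So $\Phi_B^P(M+sA)=-\sum_j1/y_j$ has nonpositive imaginary part. A
real rational function with this property has the form \eqref{eq:pick}.

In particular, $\Phi^P_B$ is nonincreasing along any segment that has a positive
semi-definite direction and contains no zero of $P$. We refer to this as
\emph{monotonicity}.

The next lemma compares the potentials before and after one differentiation.
The computation follows \cite[Section~5]{MSS2}, but we need the comparison in
both directions.

\begin{lemma}\label{lem:step}
Let $P\in\mathcal S$, $A\succcurlyeq0$, $\beta\in\R$, $t>0$ and
$Q=(\beta+\partial_A)P$. Assume that $P(M+sA)\ne0$ for $0\le s\le t$ and that
$\kappa:=\beta+\Phi_A^P(M)>0$. Let $r_k$ be the root distances of $P$ at $M$ in
the direction $A$. Then the following holds for all $B\succcurlyeq0$.
\begin{enumerate}[a)]
\item If all $r_k$ are positive and $t\kappa\le1$, then
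$\Phi^Q_B(M)\le\Phi^P_B(M+tA)$.
\item If $\sigma\ge0$ satisfies $1/r_k\le\sigma$ for all $k$ and
$t(\kappa-\sigma)\ge1$, then $\Phi^Q_B(M)\ge\Phi^P_B(M+tA)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $M$ we have $Q=P\cdot(\beta+\Phi^P_A)$ and
$\partial_B\Phi^P_A=\partial_A\Phi^P_B$. With \eqref{eq:pick}, this gives
\[
\Phi^Q_B(M)=\Phi^P_B(M)-\frac1\kappa\Big(c'+\sum_k\frac{w_k}{r_k^2}\Big).
\]
On the other hand,
\[
\Phi^P_B(M+tA)=\Phi^P_B(M)-t\Big(c'+\sum_k\frac{w_k}{r_k(r_k+t)}\Big).
\]
Therefore
\[
\kappa\big(\Phi^Q_B(M)-\Phi^P_B(M+tA)\big)
=c'(t\kappa-1)+\sum_k\frac{w_k}{r_k(r_k+t)}
\Big(t\Big(\kappa-\frac1{r_k}\Big)-1\Big).
\]
Since $-r_k\notin[0,t]$, we have $r_k(r_k+t)>0$, and both claims follow.
\end{proof}

The set of points \emph{above the roots} of $P$ is
\[
\mathcal C(P):=\{M\in\HH_d\colon P(M+B)>0\text{ for all }B\succcurlyeq0\}.
\]
At such points, all root distances are positive and all potentials are
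nonnegative. In particular,
\begin{equation}\label{eq:cone}
\mathcal C(P)\subset\mathcal C\big((1+\partial_A)P\big)
\qquad\text{for } P\in\mathcal S \text{ and } A\succcurlyeq0 .
\end{equation}

\begin{lemma}\label{lem:remove}
Let $P\in\mathcal S$, $M\in\mathcal C(P)$, $A\succcurlyeq0$ and $t>0$. If
$t\,\Phi^P_A(M)<1$, then $M-tA\in\mathcal C(P)$.
\end{lemma}

\begin{proof}
Let $B\succcurlyeq0$, and let $r_k>0$ be the root distances at $M+B$ in the
direction $A$. By monotonicity, $\sum_kt/r_k=t\,\Phi_A^P(M+B)<1$. Hence
$P(M+B-tA)>0$ by \eqref{eq:product}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We start from a positive multiple of the identity. Each time we apply an
operator $1+\partial_{A_j}$, we move the base point down by $tA_j$, and we want
the potentials to remain bounded. By Lemma~\ref{lem:step}~a), this requires a
bound on $\Phi_{A_j}$ \emph{after} the move, whereas the induction provides one
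\emph{before} the move. The two values differ substantially if one root distance
is small. We exclude this by showing that the potential is almost as large at a
higher base point. The lower bound at that point propagates by
Lemma~\ref{lem:step}~b), because the first base point certifies that there are
no roots near the second.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{f:interlace}, it suffices to bound the roots. Put
\[
\rho=\sqrt\eps,\qquad u=\alpha^{1/4},\qquad \ell=(1-\rho)^2-16u^2 .
\]
We have to show that all zeros of $x\mapsto P_n(xI)$ are at most $-\ell$. By
\eqref{eq:cone}, this polynomial is positive for $x>0$, so we may assume
$\ell>0$.

\medskip
\emph{Step 1: reduction to equal traces.}
Since $\ell$ is continuous in $\eps$ and \eqref{eq:iso} is preserved when $\eps$
grows, we may assume that $\eps$ is rational. Choose $n'\ge n$ such that
$d':=n'\eps-d$ is an integer with $d'\ge1/\alpha$. Put $A_i=0$ for $n<i\le n'$
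and
\[
\widetilde A_i=A_i\oplus\frac{\eps-\Tr(A_i)}{d'}\,I_{d'},\qquad 1\le i\le n'.
\]
These matrices are positive semi-definite, sum to $I_{d+d'}$, have norm at most
$\alpha$, and have trace exactly $\eps$. Let
$\widetilde P=\prod_i(1+\partial_{\widetilde A_i})\det$, and suppose that we know
$-\ell I\in\mathcal C(\widetilde P)$. Then, for $y>0$, the polynomial
\[
x\mapsto y^{-d'}\widetilde P(xI_d\oplus yI_{d'})
\]
is real-rooted with all zeros below $-\ell$. As $y\to\infty$, its coefficients
converge to those of the monic polynomial $P_n(xI_d)$, because each derivative
falling on the second block lowers the degree in $y$. By Hurwitz's theorem, the
zeros of the limit are at most $-\ell$.

It therefore suffices to prove $-\ell I\in\mathcal C(P_n)$ under the additional
assumption that $\Tr(A_i)=\eps$ for all $i$.

\medskip
\emph{Step 2: the case $\rho\le2u$.}
Here one base point is enough. Let $t=1-\rho$ and
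$M_j=\rho I-t\sum_{i\le j}A_i$. We claim that $M_j\in\mathcal C(P_j)$ and
$\Phi_B^{P_j}(M_j)\le\Tr(B)/\rho$ for all $B\succcurlyeq0$. This is clear for
$j=0$. Assume it for $j-1$, and let $x_k>0$ be the reciprocals of the root
distances of $P_{j-1}$ at $M_{j-1}$ in the direction $A_j$. Then
$\sum_kx_k\le\eps/\rho=\rho$, so $M_j\in\mathcal C(P_{j-1})$ by
Lemma~\ref{lem:remove}, and
\[
1+\Phi^{P_{j-1}}_{A_j}(M_j)=1+\sum_k\frac{x_k}{1-tx_k}
\le1+\frac\rho{1-\rho}=\frac1t .
\]
Lemma~\ref{lem:step}~a) and \eqref{eq:cone} complete the induction. Finally,
$M_n=-(1-2\rho)I$ and $1-2\rho=(1-\rho)^2-\rho^2\ge\ell$.

\medskip
\emph{Step 3: parameters for $\rho>2u$.}
As $\ell>0$, we have $4u<1-\rho<1-2u$, and so $u<1/6$. Define
\[
q=\frac\rho{1+4u},\qquad b=\frac1{1-q},\qquad
\varphi=qb,\qquad\varphi'=(q-u)b,\qquad\sigma=u^2b,
\]
and the step sizes
\[
t=\frac1{b(1+4u^2)},\qquad t'=\frac1{b(1-u-u^2)}.
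\]
Note that $u<q<1$ and $1+\varphi=b$. The two sequences of base points are
\[
M_j=\frac\eps\varphi I-t\sum_{i\le j}A_i
\qquad\text{and}\qquad
M_j'=\frac\eps{\varphi'}I-t'\sum_{i\le j}A_i .
\]
We check that they stay apart. First,
\[
\frac\eps{\varphi'}-\frac\eps\varphi=\frac{\eps u}{bq(q-u)}
\ge\frac{u(1+4u)^2}{b}\ge\frac{u+8u^2}b .
\]
Next, $(1-u-u^2)(1+u+3u^2)=1+u^2(1-4u-3u^2)\ge1$, and hence
\[
0<t'-t\le\frac{(1+u+3u^2)-(1-4u^2)}b=\frac{u+7u^2}b .
\]
Since $\sum_{i\le j}A_i\preccurlyeq I$ and $u^2/b=\alpha/\sigma$, we obtain
\begin{equation}\label{eq:apart}
M_j'-M_j\succcurlyeq\frac\alpha\sigma I\succcurlyeq\frac1\sigma A_i
\qquad\text{for all } i \text{ and } j .
\end{equation}

\medskip
\emph{Step 4: the induction.}
We prove for $j=0,\dots,n$ that $M_j\in\mathcal C(P_j)$ and that, for all
$B\succcurlyeq0$,
\begin{equation}\label{eq:invariant}
\Phi^{P_j}_B(M_j)\le\frac\varphi\eps\Tr(B)
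\qquad\text{and}\qquad
\Phi^{P_j}_B(M_j')\ge\frac{\varphi'}\eps\Tr(B).
\end{equation}
For $j=0$, the matrix $M_0$ is positive definite and both bounds are equalities.
Assume the claim for $j-1$, and write $P=P_{j-1}$ and $A=A_j$.

Let $x_k>0$ be the reciprocals of the root distances of $P$ at $M_{j-1}$ in the
direction $A$. The first bound in \eqref{eq:invariant} gives
$\sum_kx_k\le\varphi$. The second bound, together with \eqref{eq:apart},
monotonicity and $\Tr(A)=\eps$, gives
\[
\sum_k\frac{\sigma x_k}{\sigma+x_k}
=\Phi_A^P\Big(M_{j-1}+\frac1\sigma A\Big)
\ge\Phi_A^P(M_{j-1}')\ge\varphi' .
\]
Subtracting, we find
\[
\sum_k\frac{x_k^2}{\sigma+x_k}\le\varphi-\varphi'=ub .
\]
The $k$-th term is at least $x_k-\sigma$. Consequently,
\begin{equation}\label{eq:small-roots}
x_k\le(u+u^2)\,b
\qquad\text{and}\qquad
\sum_kx_k^2\le ub\cdot(u+2u^2)\,b\le2u^2b^2 .
\end{equation}

We now treat the first base point. Since $t\varphi<1$, Lemma~\ref{lem:remove}
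shows that $M_j\in\mathcal C(P)$, and so $M_j\in\mathcal C(P_j)$ by
\eqref{eq:cone}. From $t\le1/b$ and \eqref{eq:small-roots} we get $tx_k\le1/2$,
and therefore
\[
1+\Phi^P_A(M_j)=1+\sum_k\frac{x_k}{1-tx_k}
\le1+\varphi+2t\sum_kx_k^2\le b+4u^2b=\frac1t .
\]
Lemma~\ref{lem:step}~a) yields $\Phi_B^{P_j}(M_j)\le\Phi_B^P(M_{j-1})$, which
proves the first bound in~\eqref{eq:invariant}.

We turn to the second base point. By \eqref{eq:apart} and
$M_j\in\mathcal C(P)$, we have $M_j'+sA\in\mathcal C(P)$ for all
$s\ge-1/\sigma$. So the root distances of $P$ at $M_j'$ in the direction $A$
exceed $1/\sigma$. Moreover, $\Phi_A^P(M_j')\ge\Phi_A^P(M_{j-1}')\ge\varphi'$ by
monotonicity, and thus
\[
1+\Phi^P_A(M_j')-\sigma\ge1+\varphi'-\sigma=b(1-u-u^2)=\frac1{t'} .
\]
Lemma~\ref{lem:step}~b) yields $\Phi_B^{P_j}(M_j')\ge\Phi_B^P(M_{j-1}')$, which
proves the second bound.

\medskip
\emph{Step 5: conclusion.}
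We have shown that $M_n=-(t-\eps/\varphi)I$ belongs to $\mathcal C(P_n)$. Using
$t\ge(1-q)(1-4u^2)$ and $q+\eps/q=2\rho+16qu^2$, we get
\begin{align*}
t-\frac\eps\varphi
&\ge(1-q)\Big(1-\frac\eps q\Big)-4(1-q)u^2\\
&=(1-\rho)^2-16qu^2-4(1-q)u^2\;\ge\;\ell .
\end{align*}
Hence $-\ell I\in\mathcal C(P_n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:commuting}}

For commuting covariances, we can run the induction over the coordinates instead
of the vectors. Only the lower bound on the potential is then needed.

\begin{proof}[Proof of Theorem~\ref{thm:commuting}]
We may assume that $A_i=\diag(a_{i1},\dots,a_{id})$. The matrices
$C_j=\diag(a_{1j},\dots,a_{nj})\in\HH_n$ satisfy
\[
\Tr(C_j)=1,\qquad 0\preccurlyeq C_j\preccurlyeq\alpha I,\qquad
\sum_{j=1}^dC_j\preccurlyeq\eps I .
\]
Let $\rho=\sqrt\eps$ and fix $x\le(1-\rho)^2-\alpha$. On $\HH_n$, define
$F_0=\det$ and $F_j=(\partial_{C_j}-x)F_{j-1}$. These polynomials belong to
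$\mathcal S$ by \eqref{f:closed}. Expanding the products on diagonal matrices, we
see that
\[
F_d(I_n)=\sum_{\mathcal M}(-x)^{d-|\mathcal M|}\prod_{(i,j)\in\mathcal M}a_{ij}
=P_n(-xI_d),
\]
where $\mathcal M$ runs over the partial matchings between $\{1,\dots,n\}$ and
$\{1,\dots,d\}$. By~\eqref{f:interlace}, it suffices to show that $F_d(I_n)>0$.

Put
\[
t=\frac1{\rho(1-\rho)},\qquad
N_j=\frac1{1-\rho}I-t\sum_{l\le j}C_l,\qquad
\mathcal B_j=\{N\in\HH_n\colon 0\prec N\preccurlyeq N_j\}.
\]
Since $\frac1{1-\rho}-t\eps=1$, we have $N_j\succcurlyeq I$. We prove by
induction that $F_j>0$ on $\mathcal B_j$ and that
\[
\Phi^{F_j}_B(N_j)\ge(1-\rho)\Tr(B)\qquad\text{for all } B\succcurlyeq0 .
\]
This is clear for $j=0$. Assume it for $j-1$, and write $F=F_{j-1}$ and $C=C_j$.
For $N\in\mathcal B_{j-1}$, the segment from $N$ to $N_{j-1}$ lies in
$\mathcal B_{j-1}$, so monotonicity gives
\begin{equation}\label{eq:kappa}
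\Phi^F_C(N)-x\ge(1-\rho)-x\ge\frac1t+\alpha .
\end{equation}
In particular, $F_j=F\cdot(\Phi_C^F-x)$ is positive on
$\mathcal B_j\subset\mathcal B_{j-1}$.

Next, $N_j+sC\in\mathcal B_{j-1}$ for $-1/\alpha<s\le t$. Hence every root
distance $r_k$ of $F$ at $N_j$ in the direction $C$ satisfies $r_k\ge1/\alpha$ or
$r_k<-t$. In both cases, $1/r_k\le\alpha$. By \eqref{eq:kappa} with $N=N_j$, we
can apply Lemma~\ref{lem:step}~b) with $\beta=-x$ and $\sigma=\alpha$. It gives
$\Phi_B^{F_j}(N_j)\ge\Phi_B^F(N_{j-1})$, which completes the induction. Since
$I_n\in\mathcal B_d$, the theorem follows.
\end{proof}

\section{Construction of extremal examples}
\label{sec:examples}

\subsection{Trees}

We use vectors with random signs supported on a tree. All outcomes are then
equivalent, so that nothing can be gained by choosing one.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix integers $K>1/\alpha$ and $L\ge1$, and let $\beta=(\eps-1/K)/k$. Consider
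the rooted tree of depth $L$ in which every vertex $p$ of depth less than $L$ has
$Kk$ children, divided into groups $G_{p,1},\dots,G_{p,K}$ of size $k$. For a
leaf $p$, all groups $G_{p,g}$ are empty. The coordinates are indexed by the
vertices. Put $\delta_p=1/K$ for the root and $\delta_p=(1-\beta)/K$ otherwise.
With independent uniform signs $\xi_y$, define
\[
v_{p,g}=\sqrt{\delta_p}\,e_p+\sqrt\beta\sum_{y\in G_{p,g}}\xi_ye_y,
\qquad 1\le g\le K .
\]
These vectors are independent. Their covariances are diagonal, have entries at
most $\alpha$ and trace at most $1/K+k\beta=\eps$, and sum to $I$.

Fix an outcome. By changing the signs of the basis vectors from the root
downwards, and of the vectors $v_{p,g}$ accordingly, we may assume that all
$\xi_y$ equal $1$. Given real numbers $h_0,\dots,h_L$, let $f$ take the value
$(-1)^j(Kk)^{-j/2}h_j$ on the vertices of depth $j$. Then
$\|f\|^2=\sum_jh_j^2$, and with $a=\sqrt{1-\beta}$ and $c=\sqrt{k\beta}$,
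\[
\sum_{p,g}\langle f,v_{p,g}\rangle^2
=(h_0-ch_1)^2+\sum_{j=1}^{L-1}(ah_j-ch_{j+1})^2+a^2h_L^2 .
\]
Choose $h_j=\min(1,a/c)^j$ for $j\ge1$, and $h_0=ch_1$. Then
$ah_j-ch_{j+1}=(a-c)_+h_j$ and $h_L^2\le\|f\|^2/L$. Hence the smallest eigenvalue
is at most $(a-c)_+^2+1/L$. As $K\to\infty$, we have $a\to\sqrt{1-\alpha}$ and
$c\to\sqrt\eps$, so the claim holds for large $K$ and $L$.
\end{proof}

\subsection{Gaussian frames}

For partitions, we use that the Marchenko--Pastur law holds simultaneously for
all subfamilies of a Gaussian frame that have a given proportional size.

\begin{proof}[Proof of Proposition~\ref{prop:frames-sharp}]
Fix $0<\delta'<\delta$ and $\eta>0$. Let $d\to\infty$, and put
$n=\lceil d/\delta'\rceil$ and $m=\lfloor n/r\rfloor$. Let $g_1,\dots,g_n$ be
independent standard Gaussian vectors in $\R^d$, and put $S=\sum_ig_ig_i^\top$.
The vectors $u_i=S^{-1/2}g_i$ form a Parseval frame. Each $\|u_i\|^2$ has the
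beta distribution with parameters $d/2$ and $(n-d)/2$, and so exceeds $\delta$
with probability exponentially small in $d$. Moreover,
$\lambda_{\min}(S)/n\to(1-\sqrt{\delta'})^2$ in probability by the Bai--Yin
theorem, see~\cite{BaiSilverstein}.

For a set $J$ of $m$ indices, let $s_1,\dots,s_d$ be the singular values of the
matrix with columns $g_i/\sqrt m$, $i\in J$. With $s_*=1-\sqrt{r\delta'}+\eta$,
put
\[
Y_J=\frac1d\sum_{k=1}^d(s_*-s_k)_+ .
\]
Since $d/m\to r\delta'<1$, the Marchenko--Pastur law~\cite{BaiSilverstein} shows
that $\E\,Y_J$ has a positive limit. By Mirsky's inequality, $Y_J$ is a
$(dm)^{-1/2}$-Lipschitz function of the Gaussian entries. Gaussian concentration
thus gives $\mathbb P(Y_J=0)\le e^{-cd^2}$ for some $c>0$ and all large $d$.
There are at most $2^n=e^{O(d)}$ sets $J$. So, with probability tending to one,
\[
\lambda_{\min}\Big(\sum_{i\in J}u_iu_i^\top\Big)
\le\frac{\lambda_{\min}\big(\sum_{i\in J}g_ig_i^\top\big)}{\lambda_{\min}(S)}
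\le\frac{m\,s_*^2}{\lambda_{\min}(S)}
\qquad\text{for all } J \text{ with } |J|=m .
\]
Every partition into $r$ parts has a part contained in such a set $J$. The right
hand side converges in probability to $s_*^2/\big(r(1-\sqrt{\delta'})^2\big)$,
and it remains to let $\eta\to0$ and $\delta'\to\delta$.
\end{proof}

\end{document}
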